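\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newcommand\g{\mathfrak g}
\newcommand\h{\mathfrak h}
\newcommand\C{\mathbb C}
\newcommand\ZZ{\mathbb Z}
\newcommand\U{\mathcal U}
\newcommand\Walg{\mathcal W}
\newcommand\J{\mathcal J}
\newcommand\I{\mathcal I}
\newcommand\Orb{\mathbb O}
\newcommand\HC{\mathcal H}
\newcommand\KK{\mathcal K}
\newcommand\B{\mathcal B}
\newcommand\Nil{\mathcal N}
\newcommand\E{\mathcal E}
\newcommand\D{\mathcal D}
\newcommand\Str{\mathcal O}
\newcommand\A{\mathsf A}
\newcommand\bA{\overline{\mathsf A}}
\newcommand\Y{\mathbf Y}
\newcommand\dcell{\mathbf c}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Grk}{Grk}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
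\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\LAnn}{LAnn}
\DeclareMathOperator{\BG}{BG}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}

\title[Irreducible modules over W-algebras and Goldie ranks]
{Finite dimensional irreducible modules over W-algebras:
Schur multipliers and Goldie ranks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A finite W-algebra is attached to a semisimple Lie algebra $\g$ and a nilpotent
orbit. Its finite dimensional irreducible modules lying over a given primitive
ideal of $U(\g)$ form one orbit of a reductive centralizer. Losev and Ostrik
computed this orbit for integral central characters, and Bezrukavnikov and Losev
computed it in general. For every $\g$ and every central character we describe
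the orbit together with the Schur multipliers and the dimensions of its members.
The orbit and the multipliers are those attached to a one-sided cell of the
affine Weyl group. The dimension is the Goldie rank of the ideal times the index
of the multiplier. This proves a conjecture of Losev and Panin in all types. As
an application, we express the Goldie rank of an arbitrary primitive ideal
through the Kazhdan-Lusztig polynomials of its integral Weyl group. The proof
combines Harish-Chandra bimodules, the noncommutative Springer resolution and
the induction of cells.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Finite W-algebras}
Let $G$ be a simply connected semisimple group over $\C$, let $\g$ be its Lie
algebra and put $\U=U(\g)$. A nilpotent orbit $\Orb\subset\g$ gives rise to a
finite W-algebra $\Walg$. Fix an $\mathfrak{sl}_2$-triple $(e,h,f)$ with
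$e\in\Orb$. The group $Q=Z_G(e,h,f)$ acts on $\Walg$ by automorphisms. By a
theorem of Losev \cite{L1}, the $Q$-orbits of finite dimensional irreducible
$\Walg$-modules correspond bijectively to the primitive ideals $\J\subset\U$
with associated variety $\overline\Orb$. We write $Y_\J$ for the orbit over $\J$.

A module $V\in Y_\J$ has three basic invariants: its stabilizer $Q_V$, the Schur
multiplier $\psi_V\in H^2(Q_V,\C^\times)$ of the projective action of $Q_V$ on
$V$, and its dimension. This paper treats all three, with no restriction on the
central character.

A finite $Q$-set equipped with such multipliers is called \emph{centrally
extended} \cite{BO}. The simple modules of any finite dimensional algebra with a
rational $Q$-action form a centrally extended set. For a centrally extended
orbit $Y\ni V$, its \emph{index} $d(Y)$ is the greatest common divisor of the
dimensions of the projective representations of $Q_V$ with multiplier $\psi_V$.
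Replacing $\psi_V$ by $\psi_V^{-1}$ gives the same number.

\subsection{Known classification results}
For an integral central character, Losev and Ostrik \cite[Theorem 1.1]{LO}
proved that $Y_\J\cong\bar A/H_\sigma$. Here $\bar A$ is Lusztig's quotient of
$Q/Q^\circ$ and $H_\sigma$ is the subgroup attached to the left cell $\sigma$ of
$\J$. They proposed two extensions to other central characters \cite[\S7.6]{LO},
the first in terms of affine cells and the second in terms of the Springer
representation. Bezrukavnikov and Losev \cite[Theorem 5.2, Corollary 5.3]{BL1}
used reduction modulo $p$ to compute the $Q$-set $Y_\J$ in general through the
Springer representation.

The dimension of $V$ is tied to the Goldie rank $\Grk(\J)$, the size of the
matrices in the fraction ring of $\U/\J$. Computing Goldie ranks is a classical
problem. Joseph \cite{Jo} determined them up to one unknown scale factor for each
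left cell. Premet \cite{P} showed that $\Grk(\J)$ divides $\dim V$, that the two
are equal in type $A$, and that their ratio is unbounded in general. Losev
\cite{L2,L3} proved equality for integral central characters, for all orbits
except one in $E_8$. The best general result is due to Losev and Panin
\cite[Theorem 1.2]{LP}:
\begin{equation}\label{eq:LP}
\Grk(\J)\leqslant \dim V/d(Y_\J).
\end{equation}
They conjectured that equality holds, at least for classical $\g$
\cite[Conjecture 1.3]{LP}. Finally, for rational central characters, \cite{BL2}
expresses the dimensions of equivariantly irreducible $\Walg$-modules through
affine Kazhdan-Lusztig polynomials.

\subsection{Main theorem}\label{SS_main}
Let $\Lambda$ be the weight lattice and $W^a=W\ltimes\Lambda$ the extended affine
Weyl group. The orbit $\Orb$ corresponds to a two-sided cell $\dcell\subset W^a$.
Let $\Y$ be the centrally extended $Q$-set of simple modules over the fiber at
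$e$ of the noncommutative Springer resolution. This is the finite set that
describes the asymptotic Hecke algebra of $\dcell$. Its $Q$-orbits $\Y_\Sigma$
are labelled by the right cells $\Sigma\subset\dcell$, see Theorem \ref{Thm:B}.

Let $\J$ be any primitive ideal with associated variety $\overline\Orb$. We can
write $\J=\J(w\mu)$, where $\mu$ is dominant, and $w$ lies in the integral Weyl
group $W_\mu$ and is longest in its coset modulo the stabilizer of $\mu$. Fix a
regular dominant $\lambda\in\mu+\Lambda$, so that $W_\lambda=W_\mu$. Let
$\sigma\subset W_\lambda$ be the left cell of $w$, and let $w_\lambda$ be the
longest element of $W_\lambda$. We embed $W_\lambda$ into $W^a$ by sending $y$ to
the affine transformation
\begin{equation}\label{eq:embed}
\nu\mapsto y(\nu-\lambda)+\lambda .
\end{equation}
By Lemma \ref{Lem:x}, there is $x\in W^a$ such that $y\mapsto x^{-1}yx$ takes the
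simple reflections of $W_\lambda$ to simple reflections of $W^a$. Let $\Sigma$ be
the right cell of $W^a$ containing $x^{-1}\sigma^{-1}w_\lambda x$.

\begin{Thm}\label{Thm:main}
We have $\Sigma\subset\dcell$, and the following holds.
\begin{enumerate}
\item There is a $Q$-equivariant bijection $Y_\J\cong\Y_\Sigma$ that preserves
the Schur multipliers.
\item Every $V\in Y_\J$ satisfies $\dim V=d(\Y_\Sigma)\cdot\Grk(\J)$.
\end{enumerate}
In particular, \eqref{eq:LP} is an equality for every primitive ideal in the
enveloping algebra of every semisimple Lie algebra.
\end{Thm}

The theorems of \cite{LO,BL1} say how $Q$ permutes the simple factors of the
algebra $\bigoplus_{V\in Y_\J}\End(V)$. Theorem \ref{Thm:main} identifies this
algebra up to $Q$-equivariant Morita equivalence and gives the size of the
factors. If we forget the multipliers, (1) becomes the first conjecture of
\cite[\S7.6]{LO}, with $\Y$ as the finite set attached to $\dcell$. For integral
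$\lambda$, comparison with \cite[Theorem 1.1]{LO} gives
$\Y_\Sigma\cong\bar A/H_\sigma$.

For rational $\lambda$, an embedding of $Y_\J$ into the set of simple modular
representations, and hence into $\Y$, is already constructed in \cite{BL1}. A
parallel between the multipliers on the two sides motivated the example of
\cite{BDD}. Our proof of (1) covers all $\lambda$ and does not use the
classification theorems of \cite{LO,BL1}. The principal new assertion is (2).

\subsection{Discussion}
The ratio $\dim V/\Grk(\J)$ divides the multiplicity of $V$ in the restriction
to $\Walg$ of any Harish-Chandra bimodule annihilated by $\J$. So (2) will follow
from \eqref{eq:LP} once we have enough bimodules to make the greatest common
divisor of these multiplicities divide $d(Y_\J)$. In \cite{L2,L3} the
corresponding input is a one-dimensional $\Walg$-module with special properties.
We produce the bimodules only virtually, in a Grothendieck group.

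To do so, we replace $\U_\lambda$ by a Morita equivalent filtered deformation of
the noncommutative Springer resolution. Modulo smaller orbits, the class of a
primitive quotient then becomes a Kazhdan-Lusztig basis element of $\ZZ W^a$, up
to sign and conjugation. By Bezrukavnikov's theorem, its restriction to $e$ is a
simple class. The restriction also has the form $\beta\otimes\beta^*$, and a sum
of squares argument gives (1).

Next, Geck's induction theorem shows that the classes of bimodules annihilated by
the ideal generate a right ideal of $\ZZ W^a$ that contains the whole cell
$\Sigma$. This holds over $\ZZ$, which is what a statement about greatest common
divisors requires. Every projective representation of $Q_V$ with the correct
multiplier is accounted for in that cell, and (2) follows.

\subsection{Applications}\label{SS_appl}
Theorem \ref{Thm:main} shows that $\J$ is completely prime if and only if
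$\dim V=d(Y_\J)$. It also determines Joseph's scale factors. Write
$$[L(v\lambda)]=\sum_{y\in W_\lambda}a_{v,y}[\Delta(y\lambda)],\qquad v\in W_\lambda.$$
Up to sign, the integers $a_{v,y}$ are values at $1$ of Kazhdan-Lusztig
polynomials of $W_\lambda$. Let $b$ be the dimension of the Springer fiber of
$e$, and define polynomials on $\h^*$ by
$$f_v(\eta)=\sum_{y\in W_\lambda}a_{v,y}\,(\lambda,y\eta)^b ,$$
where $W_\lambda$ acts linearly. Let $\delta$ be the Duflo involution in $\sigma$.

\begin{Cor}\label{Cor:formula}
The numbers $f_v(\eta)$ with $v\in\sigma^{-1}$ and $\eta\in\lambda+\Lambda$
generate an infinite cyclic subgroup of $\C$. If $g_\sigma$ is a generator, then
$$\Grk(\J)=|f_\delta(\mu)/g_\sigma|.$$
To find $g_\sigma$ it suffices to use the finitely many points
$\eta=\lambda+\sum n_i\omega_i$ with $n_i\in\ZZ_{\geqslant0}$ and
$\sum n_i\leqslant b$, where the $\omega_i$ are the fundamental weights.
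\end{Cor}

\begin{Ex}
Let $\g$ be of type $G_2$, $\lambda=\rho/2$ and $\sigma=\{1\}$. The positive
integral coroots are those of heights $2$ and $4$. They are orthogonal, and
$b=2$. If $m,n$ are their values at $\eta$, then $f_1(\eta)$ is proportional to
$mn$. On $\lambda+\Lambda$ the pair $(m,n)$ runs over all pairs of integers of
opposite parity. So the maximal ideal with parameters $m,n>0$ has Goldie rank
$mn/2$. The pairs $(1,2)$ and $(2,1)$ give the two completely prime ideals that
Joseph found for the $8$-dimensional orbit.
\end{Ex}

\subsection{Structure of the paper}
Sections \ref{S_HC}--\ref{S_Springer} collect known facts, and easy consequences
of them, about Harish-Chandra bimodules, W-algebras and the noncommutative
Springer resolution. Section \ref{S_deform} connects these three subjects.
Theorem \ref{Thm:main} and Corollary \ref{Cor:formula} are proved in Section
\ref{S_proof}.

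\subsection{Conventions and notation}
We fix a Cartan subalgebra $\h$ and a system of positive roots. The Killing form
$(\cdot,\cdot)$ identifies $\g$ with $\g^*$. The Verma module $\Delta(\eta)$ and
its simple quotient $L(\eta)$ have highest weight $\eta-\rho$. The annihilator of
$L(\eta)$ is $\J(\eta)$, and $\U_\eta$, $\Walg_\eta$ are the central reductions.
A weight $\eta$ is dominant if $\langle\eta,\alpha^\vee\rangle\notin\ZZ_{<0}$ for
all positive roots $\alpha$.

The flag variety is $\B$, the nilpotent cone is $\Nil$, the Slodowy slice at $e$
is $S$, and $\partial\Orb=\overline\Orb\setminus\Orb$. For a $\C[\g]$-module $F$
we put $F|_S=\C[S]\otimes_{\C[\g]}F$. The multiplicity along $\overline\Orb$ of a
module supported on $\overline\Orb$ is denoted by $\mult$.

The Kazhdan-Lusztig basis of a group ring is
$C_u=\sum_y(-1)^{\ell(u)-\ell(y)}P_{y,u}(1)\,y$. The right preorder
$\leqslant_R$ is normalized so that $1$ is maximal. We write $v<_Ru$ if
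$v\leqslant_Ru$ and $v,u$ lie in different right cells.

The notation of Subsection \ref{SS_main} is kept throughout, and we put
$\I=\J(w\lambda)$. This ideal has regular central character and associated
variety $\overline\Orb$.

\section{Preliminaries on Harish-Chandra bimodules}\label{S_HC}
\subsection{Bernstein-Gelfand equivalence}
Let $\HC$ be the category of Harish-Chandra $\U$-bimodules whose left action
factors through $\U_\lambda$. Equivalently, its objects are the finitely
generated $\U_\lambda$-modules with a rational $G$-action for which the action
map is equivariant. For a bimodule $N$, let $N^t$ be obtained by exchanging the
two sides with the Chevalley anti-involution. By \cite[Theorem 5.9]{BG}, the
functor
$$\BG(N)=N^t\otimes_\U\Delta(\lambda)$$
is an equivalence from $\HC$ to the part of category $\Str$ with weights in
$\lambda+\Lambda$. We identify $K_0(\HC)$ with the free abelian group
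$\ZZ[\Lambda]$ on the symbols $[\nu]$, $\nu\in\Lambda$, so that $[\nu]$
corresponds to $[\Delta(\lambda-\nu)]$. The projective objects of $\HC$ are the
direct summands of the bimodules $\U_\lambda\otimes L$, with $L$ a finite
dimensional $G$-module. Their classes span $K_0(\HC)$.

Let $\D$ be the sheaf of $(\lambda-\rho)$-twisted differential operators on $\B$.
By \cite{BB}, global sections identify weakly $G$-equivariant coherent
$\D$-modules with $\HC$, and $\U_\lambda$ has finite global dimension. Put
$N_\nu=\Gamma(\D\otimes_{\Str}\Str(\nu))$. Its right central character is
$\lambda-\nu$, and
\begin{equation}\label{eq:Nnu}
[N_\nu]=[\nu].
\end{equation}
Indeed, $[\BG(N_\nu)]$ and $[\Delta(\lambda-\nu)]$ are coherent families that
agree at $\nu=0$, where the central character is regular.

The group $W^a$ acts on $\Lambda$ by affine transformations, and hence on
$\ZZ[\Lambda]$. The ring $\ZZ W^a$ acts faithfully, because finitely many
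distinct elements of $W^a$ take distinct values at a generic $\nu$. Under
\eqref{eq:embed}, an element $y\in W_\lambda$ sends $[\Delta(\eta)]$ to
$[\Delta(y\eta)]$.

\subsection{Simple bimodules and cells}
For $u\in W_\lambda$ let $M_u\in\HC$ be the simple object with
$\BG(M_u)=L(uw_\lambda\lambda)$. It is a $\U_\lambda$-bimodule. We use the
following results of Duflo, Joseph and Vogan, see \cite{Ja,V}.
\begin{itemize}
\item[(H1)] We have $\LAnn M_u=\J(w_\lambda u^{-1}\lambda)$, and
$\LAnn M_u\subset\LAnn M_v$ if and only if $v\leqslant_Ru$. Thus $\LAnn M_u=\I$
exactly when $u$ lies in the right cell $\sigma^{-1}w_\lambda$. For such $u$ and
$v<_Ru$, the bimodule $M_v$ is supported on $\partial\Orb$.
\item[(H2)] The socle of the bimodule $\U/\I$ is $M_{\delta w_\lambda}$, and the
quotient by the socle is supported on $\partial\Orb$.
\end{itemize}

\begin{Lem}\label{Lem:action}
If $N\in\HC$ is projective, then $[M_u\otimes_\U N]=C_uw_\lambda[N]$.
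\end{Lem}
\begin{proof}
We have $\BG(M_u\otimes_\U N)=N^t\otimes_\U L(uw_\lambda\lambda)$. The functor
$N^t\otimes_\U\bullet$ is a projective functor, so it is exact and commutes with
the Weyl group on $K_0$ \cite[\S3]{BG}. That is,
$[N^t\otimes_\U\Delta(y\lambda)]=y[N^t\otimes_\U\Delta(\lambda)]$ for
$y\in W_\lambda$. It remains to apply the Kazhdan-Lusztig character formula
$[L(uw_\lambda\lambda)]=C_uw_\lambda[\Delta(\lambda)]$.
\end{proof}

\subsection{Multiplicities and Goldie ranks}
The next lemma is a form of the additivity principle of Joseph and Small.

\begin{Lem}\label{Lem:Goldie}
For a finitely generated left $\U/\J$-module $N$, the number $\mult N$ is an
integer multiple of $\mult(\U/\J)/\Grk(\J)$.
\end{Lem}
\begin{proof}
Multiplicity is additive, so it vanishes on $(\U/\J)/(\U/\J)c$ for every regular
element $c$. Hence it vanishes on all finitely generated torsion modules, and
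factors through the Grothendieck group of the fraction ring of $\U/\J$. This
group is $\ZZ$, and the class of $\U/\J$ in it is $\Grk(\J)$.
\end{proof}

\section{Preliminaries on W-algebras}\label{S_W}
\subsection{The functor $\bullet_\dagger$}
Losev constructed a functor $M\mapsto M_\dagger$ from Harish-Chandra
$\U$-bimodules to $Q$-equivariant $\Walg$-bimodules. It has the following
properties, see \cite[Theorem 1.3.1, \S\S3.3--3.4]{L1} and \cite[\S4.3]{LO}.
\begin{itemize}
\item[(W1)] It is exact and monoidal, and $(\U_\eta)_\dagger=\Walg_\eta$.
\item[(W2)] A good filtration on $M$ induces a $Q$-stable exhaustive filtration
on $M_\dagger$, bounded below, with $\gr M_\dagger=(\gr M)|_S$. Here $\C[S]$ has
the positive Kazhdan grading. The functor and its monoidal structure are defined
on Rees bimodules, so this identification respects filtered maps and filtered
products.
\item[(W3)] If $M$ is supported on $\overline\Orb$, then $\dim M_\dagger=\mult M$
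and $\LAnn(M_\dagger)=(\LAnn M)_\dagger$. Also
$(\U/\J)_\dagger=\bigoplus_{V\in Y_\J}\End(V)$.
\end{itemize}

Let $N$ be a Harish-Chandra bimodule with $\J N=0$. By equivariance, all
$V\in Y_\J$ occur in the left module $N_\dagger$ with the same multiplicity
$[N_\dagger:V]$. Therefore
\begin{equation}\label{eq:mult}
\mult N=|Y_\J|\,\dim V\,[N_\dagger:V],\qquad \mult(\U/\J)=|Y_\J|(\dim V)^2 .
\end{equation}
Lemma \ref{Lem:Goldie} now reads
\begin{equation}\label{eq:div}
[N_\dagger:V]\in\frac{\dim V}{\Grk(\J)}\,\ZZ .
\end{equation}

Suppose that $P\in\HC$ is projective as a left $\U_\lambda$-module, and put
$P^\vee=\Hom_\U(P,\U_\lambda)$. This is a Harish-Chandra bimodule. The evaluation
$P\otimes_\U P^\vee\to\U_\lambda$ and the coevaluation $\U\to P^\vee\otimes_\U P$
satisfy the usual two identities, and a monoidal functor preserves them. This
gives one more property.
\begin{itemize}
\item[(W4)] $P_\dagger$ is a finitely generated projective left
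$\Walg_\lambda$-module with dual $P^\vee_\dagger$.
\end{itemize}

\subsection{Translation to the walls}
The following proposition compares $\J$ with the regular ideal $\I$. For the
underlying sets, compare \cite[Corollary 5.3]{BL1}.

\begin{Prop}\label{Prop:wall}
Put $P=N_{\lambda-\mu}$ and $\mathsf T=\Hom_\Walg(P_\dagger,\bullet)$. Then $P$
is projective, and $\mathsf T$ gives an isomorphism $Y_\I\cong Y_\J$ of centrally
extended sets. If $N\in\HC$ and $\I N=0$, then $N'=P^\vee\otimes_\U N$ satisfies
$\J N'=0$ and $[N'_\dagger:\mathsf TV]=[N_\dagger:V]$ for $V\in Y_\I$.
\end{Prop}
\begin{proof}
On $\D$-modules, the functor $\Hom_\U(P,\bullet)$ is
$\Gamma(\Str(\mu-\lambda)\otimes\bullet)$. Since $\mu$ is dominant, it is exact,
and $\End_\U(P)^{opp}=\U_\mu$ \cite{BB}. It is the translation functor from
$\lambda$ to $\mu$. So it takes modules with annihilator $\I$ to modules with
annihilator $\J$ \cite[5.4--5.8]{Ja}. Since $N$ is a quotient of a free
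$\U/\I$-module, we get $\J N'=0$.

By (W1) and (W4), $P_\dagger$ is projective and
$\End_\Walg(P_\dagger)^{opp}=\Walg_\mu$. Hence $\mathsf T$ is exact, it sends each
simple module to a simple module or to zero, and the nonzero images of distinct
simples are distinct. By (W3), the left module
$\mathsf T(\U/\I)_\dagger=(P^\vee\otimes_\U\U/\I)_\dagger$ has annihilator
$\J_\dagger$. So $Y_\J$ consists of the nonzero modules $\mathsf TV$ with
$V\in Y_\I$.

The bimodule $P^\vee_\dagger$ is $Q$-equivariant and $Q$ is transitive on $Y_\I$.
So all $\mathsf TV$ are nonzero and the bijection is equivariant. The projective
action of $Q_V$ on $V$ induces one on $\mathsf TV=P^\vee_\dagger\otimes_\Walg V$
with the same multiplier. The last claim follows from
$N'_\dagger=\mathsf TN_\dagger$.
\end{proof}

\section{Reminder on the noncommutative Springer resolution and cells}
\label{S_Springer}
\subsection{The algebra $\A$}
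Bezrukavnikov and Mirkovi\'c \cite{BM} constructed a
$G\times\C^\times$-equivariant tilting bundle $\E$ on $T^*\B$ that has $\Str$ as
a direct summand. Here $\C^\times$ dilates the fibers. Thus
$\Ext^{>0}(\E,\E)=0$, the algebra $\A=\End(\E)^{opp}$ is finite over $\C[\Nil]$
and has finite global dimension, and $\RHom(\E,\bullet)$ is a derived
equivalence, also for $G$-equivariant objects. We use it to identify the
Grothendieck group of finitely generated equivariant $\A$-modules with
$$K^G(T^*\B)=\ZZ[\Lambda],\qquad [\Str(\nu)]=[\nu].$$
Let $\epsilon\in\A$ be the idempotent of the summand $\Str$. Then
$\epsilon\A\epsilon=\C[\Nil]$ and $[\A\epsilon]=[0]$.

Let $\KK$ be the Grothendieck group of finitely generated $G$-equivariant
$\A\otimes_{\C[\g]}\A^{opp}$-modules. The functor $\otimes^L_\A$ makes it a ring
acting on $\ZZ[\Lambda]$. For a closed $G$-stable subset $Z\subset\Nil$, the
modules supported on $Z$ span a two-sided ideal $\KK_Z$. We need to know that
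such a span carries no new relations. The argument is standard, compare \cite{AV}.

\begin{Lem}\label{Lem:inj}
Let $\mathcal C$ be the category of finitely generated $G$-equivariant modules
over a finite equivariant $\C[\Nil]$-algebra. Let $\mathcal C_Z$ be the
subcategory of modules supported on $Z$. Then
$K_0(\mathcal C_Z)\to K_0(\mathcal C)$ is injective.
\end{Lem}
\begin{proof}
It suffices to treat $K_0(\mathcal C_{Z})\to K_0(\mathcal C_{Z'})$ when
$Z'\setminus Z$ is one orbit. The objects of $\mathcal C_{Z'}/\mathcal C_Z$ have
finite length, and its simple objects have only scalar endomorphisms. By
d\'evissage, its $K_1$ is generated by scalar automorphisms of objects. These
lift to $\mathcal C_{Z'}$. So the boundary map to $K_0(\mathcal C_Z)$ in
Quillen's localization sequence vanishes.
\end{proof}

\subsection{Restriction to the slice}
Let $\bA$ be the maximal semisimple quotient of the fiber of $\A$ at $e$, and put
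$\Y=\Irr\bA$. Note that $\epsilon\bA\epsilon=\C$.

For finite dimensional semisimple algebras $R',R$ with rational $Q$-actions, let
$K^Q(R',R)$ be the Grothendieck group of finite dimensional equivariant
$R'$-$R$-bimodules. Linear duality $\alpha\mapsto\alpha^*$ and the product
$\otimes_R$ are defined on these groups. By d\'evissage, $K^Q(\bA,R)$ is also the
Grothendieck group of finite dimensional equivariant $\A$-$R$-bimodules supported
at $e$. So $\KK$ acts on it on the left by $\otimes^L_\A$. Similarly $\KK$ acts
on $K^Q(R,\bA)$ on the right, and both actions commute with $\otimes_R$.

Since $G\times S\to\g$ is smooth, $G$-equivariant modules have no higher Tor with
$\C[S]$ over $\C[\g]$. Since also $S\cap\overline\Orb=\{e\}$, the functor
$F\mapsto F|_S$ and Lemma \ref{Lem:inj} give a homomorphism of $\KK$-bimodules
$$\res:\KK_{\overline\Orb}\to K^Q(\bA,\bA)$$
that vanishes on $\KK_{\partial\Orb}$.

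\subsection{The Kazhdan-Lusztig basis}
The bundle $\E$ identifies $\KK$ with the equivariant $K$-group of the Steinberg
variety. Part (a) below is the theorem of Kazhdan-Lusztig and Ginzburg at $q=1$
\cite[Chapter 7]{CG}. Part (b) is due to Bezrukavnikov \cite[Theorems 54,
55]{B}: the Kazhdan-Lusztig elements are, up to sign, the classes of simple
perverse $\A$-bimodules, and these are the minimal extensions of simple
equivariant bimodules on orbits. Part (c) is \cite[Proposition 8.25]{BL2}. The
simple reflections of $W^a$ are taken with respect to the alcove dictated by the
normalization of $\E$. Which alcove this is will not matter.

\begin{Thm}\label{Thm:B}
\begin{itemize}
\item[(a)] The action on $\ZZ[\Lambda]$ identifies $\KK$ with $\ZZ W^a$.
\item[(b)] Each ideal $\KK_Z$ is spanned by the elements $C_z$ that it contains.
We have $C_z\in\KK_{\overline\Orb}\setminus\KK_{\partial\Orb}$ exactly when
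$z\in\dcell$. There is a bijection $z\mapsto\mathsf L_z$ from $\dcell$ to the set
of simple $Q$-equivariant $\bA$-bimodules such that $\res C_z=\pm[\mathsf L_z]$.
\item[(c)] This bijection identifies the asymptotic Hecke ring of $\dcell$ with
$K^Q(\bA,\bA)$. In particular, right cells $\Sigma\subset\dcell$ correspond to
$Q$-orbits $\Y_\Sigma\subset\Y$, and $z\in\Sigma$ if and only if the left module
$\mathsf L_z$ is a sum of modules from $\Y_\Sigma$.
\end{itemize}
\end{Thm}

\begin{Lem}\label{Lem:dual}
For $z\in W^a$ and $\alpha\in K^Q(\bA,R)$ we have $(z\alpha)^*=\alpha^*z^{-1}$.
\end{Lem}
\begin{proof}
The functor $F\mapsto F^\natural=\RHom_{\A^{opp}}(F,\A)$ induces a map
$\KK\to\KK$. For a finite dimensional module $X$ we have
$(F\otimes^L_\A X)^*=\RHom_{\A^{opp}}(F,X^*)=X^*\otimes^L_\A F^\natural$. So we
must show that $z^\natural=z^{-1}$.

The functor $F^\natural\otimes^L_\A\bullet$ is left adjoint to
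$F\otimes^L_\A\bullet$. Hence $z^\natural$ is adjoint to $z$ for the Euler form
$\sum_i(-1)^i\dim\Ext^i_\A(\bullet,\bullet)^G$ on $\ZZ[\Lambda]$. As a virtual
$G$-module, $\sum_i(-1)^iH^i(T^*\B,\Str(\nu))$ is induced from the character
$\nu$ of a maximal torus. So the basis $[\nu]$ is orthonormal for this form. The
element $z$ permutes the basis, so its adjoint is $z^{-1}$. We conclude by
Theorem \ref{Thm:B}(a).
\end{proof}

\subsection{Parabolic subgroups}
\begin{Lem}\label{Lem:x}
There is $x\in W^a$ such that $y\mapsto x^{-1}yx$ takes the simple reflections of
$W_\lambda$ to simple reflections of $W^a$. For any such $x$ and $u\in W_\lambda$
we have $x^{-1}C_ux=C_{x^{-1}ux}$, where $C_u$ is formed in $W_\lambda$.
\end{Lem}
\begin{proof}
Put $\lambda'=\operatorname{Re}\lambda+t\operatorname{Im}\lambda$ for a generic
real $t$. Then $\lambda'$ has the same integral coroots as $\lambda$, with the
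same values. Consider the alcove containing $\lambda'+s\rho$ for small $s>0$. The
reflections in its walls through $\lambda'$ are the simple reflections of
$W_\lambda$. Take for $x$ an element that moves the base alcove to this one. The
last claim holds because Kazhdan-Lusztig polynomials do not change on passing to
a standard parabolic subgroup.
\end{proof}

We will use two more facts about cells. The first is due to Mathas \cite{M}, see
also \cite[Theorem 2.3, \S2.4]{Lu}. The second is Geck's induction theorem
\cite{G}, which holds for all Coxeter groups. It passes to $W^a$ because
$C_{z\omega}=C_z\omega$ when $\ell(\omega)=0$.
\begin{itemize}
\item[(C1)] For $u\in W_\lambda$ there is $u'$ in the right cell of $u$ such that
$C_uw_\lambda\in\pm C_{u'}+\sum_{v<_Ru}\ZZ C_v$.
\item[(C2)] Let $W'\subset W^a$ be a standard parabolic subgroup, and let $D$ be
the set of $y\in W^a$ that are shortest in $W'y$. Let $\Omega\subset W'$ be
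closed under going down in $\leqslant_R$. Then $\Omega D$ is a union of right
cells, and
$$\sum_{z\in\Omega D}\ZZ C_z=\sum_{v\in\Omega,\ y\in D}\ZZ\,C_v\,y .$$
\end{itemize}

\section{A deformation of $\A$ and the functor $\bullet_\dagger$}\label{S_deform}
In this section we attach an element of $\KK$ to each Harish-Chandra
$\U_\lambda$-bimodule. We compute it for the bimodules $M_u$, and then we compute
its restriction to the slice for $\U/\I$.

\subsection{A Morita equivalence}
Quantizing a tilting bundle is a known device, used for instance for Procesi
bundles in \cite{L4}.

\begin{Prop}\label{Prop:Morita}
There is $P\in\HC$ with the following properties.
\begin{enumerate}
\item $P$ is projective over $\U_\lambda$ and has $\U_\lambda$ as a direct
summand.
\item The algebra $\A_\lambda=\End_\U(P)^{opp}=P^\vee\otimes_\U P$ has an algebra
filtration with $\gr\A_\lambda=\A$, which is a good filtration of a
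Harish-Chandra bimodule. The idempotent of the summand $\U_\lambda$ has degree
$0$ and symbol $\epsilon$. We denote it by $\epsilon$ as well.
\item For $N\in\HC$ and a $G$-stable good filtration on the $\A_\lambda$-module
$P^\vee\otimes_\U N$, we have $[\gr(P^\vee\otimes_\U N)]=[N]$ in $\ZZ[\Lambda]$.
\end{enumerate}
\end{Prop}
\begin{proof}
{\it Step 1.} Let $\D_\hbar$ be the Rees sheaf of $\D$. View $\E$ as a graded,
locally projective module over $\D_\hbar/(\hbar)$ on $\B$. We lift it
successively to equivariant graded locally projective modules over
$\D_\hbar/(\hbar^n)$. Locally, lifts exist and are unique up to isomorphism,
since idempotents lift. So the obstruction at each step lies in the second
$G\times\C^\times$-equivariant cohomology of a grading shift of
$\mathcal End(\E)$. This space is zero, because the group is reductive and
$\Ext^2(\E,\E)=0$. We lift the summand $\Str$ to $\D_\hbar$ and lift its
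complement separately.

The grading is bounded below, so each graded component stabilizes as $n$ grows.
Take the sum of the stable components and set $\hbar=1$. We get a weakly
equivariant $\D$-module $\E_\lambda$ with a good filtration, such that
$\gr\E_\lambda=\E$ and $\D$ is a filtered direct summand. Put
$P=\Gamma(\E_\lambda)$.

{\it Step 2.} Locally, $\E_\lambda$ is a filtered direct summand of a filtered
free module. Let $\mathcal F$ be a weakly equivariant coherent $\D$-module with a
$G$-stable good filtration. Then $\mathcal Hom_\D(\E_\lambda,\mathcal F)$ has an
exhaustive filtration, bounded below, with associated graded
$\mathcal Hom(\E,\gr\mathcal F)$. We obtain a spectral sequence
\begin{equation}\label{eq:ss}
\Ext^*(\E,\gr\mathcal F)\ \Longrightarrow\
\Ext^*_\D(\E_\lambda,\mathcal F)=\Ext^*_{\U_\lambda}(P,\Gamma(\mathcal F)).
\end{equation}
For $\mathcal F=\E_\lambda$ it gives $\gr\A_\lambda=\A$ and $\Ext^{>0}(P,P)=0$.
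In particular $\Ext^{>0}(P,\U_\lambda)=0$. As $P$ is finitely generated of finite
projective dimension, it is projective. This proves (1).

The right action of $\xi\in\g$ on $\E_\lambda$ is its left action minus the
derivative of the $G$-action. So it has degree at most $1$, with symbol
$\xi\in\C[\Nil]\subset\A$. Since $\A$ is finite over $\C[\Nil]$, we get (2).

{\it Step 3.} For general $\mathcal F$, the pages of \eqref{eq:ss} are finitely
generated equivariant $\A$-modules. So the spectral sequence stabilizes and
preserves Euler characteristics. Take $\mathcal F=\D\otimes\Str(\nu)$. Since $P$
is projective, we get $[\gr(P^\vee\otimes_\U N_\nu)]=[\nu]$. Both sides of (3)
are additive in $N$, so (3) follows from \eqref{eq:Nnu}.
\end{proof}

\subsection{Classes of Harish-Chandra bimodules}
From now on $P$ is as in Proposition \ref{Prop:Morita}. For a Harish-Chandra
$\U_\lambda$-bimodule $M$ put
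$$\Psi(M)=P^\vee\otimes_\U M\otimes_\U P .$$
This is a $G$-equivariant $\A_\lambda$-bimodule. Choose a $G$-stable good
bimodule filtration on it. The adjoint action of $\g$ preserves the filtration,
so $\gr\Psi(M)$ is a module over $\A\otimes_{\C[\g]}\A^{opp}$. In particular it
is finite over $\C[\g]$, and the filtration is also good for each one-sided
action. The class
$$\cl(M)=[\gr\Psi(M)]\in\KK=\ZZ W^a$$
is independent of the filtration and additive in $M$. If $M$ is supported on $Z$,
then so is $\Psi(M)$, and $\cl(M)\in\KK_Z$.

\begin{Prop}\label{Prop:class}
For $u\in W_\lambda$ we have $\cl(M_u)=C_uw_\lambda$.
\end{Prop}
\begin{proof}
Let $N\in\HC$ be projective. By Morita equivalence, $P^\vee\otimes_\U N$ is
projective over $\A_\lambda$, and
$$\Psi(M_u)\otimes_{\A_\lambda}(P^\vee\otimes_\U N)=P^\vee\otimes_\U(M_u\otimes_\U N).$$
Consider the spectral sequence from $\operatorname{Tor}^\A$ of the associated
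graded modules to $\operatorname{Tor}^{\A_\lambda}$. It preserves Euler
characteristics. So Proposition \ref{Prop:Morita}(3) gives
$\cl(M_u)[N]=[M_u\otimes_\U N]$, which is $C_uw_\lambda[N]$ by Lemma
\ref{Lem:action}. The classes $[N]$ span $\ZZ[\Lambda]$, and $\ZZ W^a$ acts on
this group faithfully.
\end{proof}

\subsection{The restriction of a primitive quotient}
Put $R=(\U/\I)_\dagger=\bigoplus_{V\in Y_\I}\End(V)$.

\begin{Prop}\label{Prop:square}
There is $\alpha\in K^Q(\bA,R)$ such that
$$\res\cl(\U/\I)=\alpha\otimes_R\alpha^*,\qquad \epsilon\alpha=[R]\in K^Q(\C,R).$$
\end{Prop}
\begin{proof}
By (W1) and (W2), $\mathsf B=(\A_\lambda)_\dagger$ is a filtered algebra with a
$Q$-action, and $\gr\mathsf B=\A|_S$. Consider the equivariant
$\mathsf B$-$R$-bimodule $X=P^\vee_\dagger\otimes_\Walg R$ and the equivariant
$R$-$\mathsf B$-bimodule $X'=R\otimes_\Walg P_\dagger$. Both are finite
dimensional, and $\epsilon X=R$. By (W4) we have $X=\Hom_R(X',R)$. The trace form
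of $R$ is $Q$-invariant and nondegenerate, so $X'\cong X^*$. Thus (W1) gives an
isomorphism of equivariant $\mathsf B$-bimodules
$$\Psi(\U/\I)_\dagger\cong X\otimes_RX^* .$$

Let $\mathsf B_{\leqslant k}$ be the terms of the filtration of $\mathsf B$. The
subspaces $\mathsf B_{\leqslant k}X$ form a finite filtration of $X$ by
$Q$-stable right $R$-submodules. Then $\gr X$ is a finite dimensional graded
$\A|_S$-module, so it is supported at $e$. Put $\alpha=[\gr X]$. We have
$\epsilon\alpha=[\gr(\epsilon X)]=[R]$.

Give $X^*$ the dual filtration and $X\otimes_RX^*$ the product filtration. As $R$
is semisimple, the associated graded of the latter is
$\gr X\otimes_R(\gr X)^*$. By (W2), the same bimodule has a second finite
filtration, with associated graded $(\gr\Psi(\U/\I))|_S$. The class of the
associated graded does not depend on the choice of a good filtration, and the
proposition follows.
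\end{proof}

\section{Proof of the main theorem}\label{S_proof}
\subsection{Preparation for the proof}
The following lemma rests on a sum of squares argument, of the kind used in the
proof of \cite[Theorem 2.3]{Lu}. For a $Q$-orbit $Y'\subset\Y$ put
$\bA_{Y'}=\bigoplus_{L\in Y'}\End(L)$. These are pairwise non-isomorphic simple
equivariant bimodules, and their sum is $\bA$.

\begin{Lem}\label{Lem:squares}
Let $\beta\in K^Q(\bA,R)$. Suppose that $\beta\otimes_R\beta^*=\pm[\mathsf L]$
for a simple equivariant $\bA$-bimodule $\mathsf L$. Then
$\mathsf L\cong\bA_{Y'}$ for an orbit $Y'$, which is isomorphic to $Y_\I$ as a
centrally extended set. Moreover, $\pm\beta$ is the class of an
$\bA_{Y'}$-$R$-bimodule.
\end{Lem}
\begin{proof}
Since $Q$ is reductive, the categories of equivariant bimodules are semisimple.
For equivariant $\bA$-$R$-bimodules $B_1,B_2$ we have
$B_1\otimes_RB_2^*=\Hom_{R^{opp}}(B_2,B_1)$. Hence, for morphisms of equivariant
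bimodules,
$$\Hom(\bA,B_1\otimes_RB_2^*)=\Hom(B_2,B_1).$$
Write $\beta=\sum n_i[B_i]$ with distinct simple $B_i$. Then
$\sum n_i^2=\pm\dim\Hom(\bA,\mathsf L)$. The left side is positive and the
dimension on the right is at most $1$. So the sign is $+$, we have
$\mathsf L\cong\bA_{Y'}$ for some $Y'$, and $\beta=\pm[B]$ for a simple $B$.

Write $B=\bigoplus L\otimes B_{L,V}\otimes V^*$, where $L\in\Y$, $V\in Y_\I$ and
the $B_{L,V}$ are multiplicity spaces. The isomorphism
$B\otimes_RB^*\cong\bA_{Y'}$ shows that $B_{L,V}=0$ for $L\notin Y'$, and that
the vectors $(\dim B_{L,V})_V$ for $L\in Y'$ are orthonormal. So there is an
injection $\phi:Y'\to Y_\I$ with $B=\bigoplus_{L\in Y'}L\otimes\phi(L)^*$. It is
$Q$-equivariant, hence bijective. The common stabilizer of $L$ and $\phi(L)$ acts
linearly on $L\otimes\phi(L)^*$, compatibly with the bimodule structure. So the
multipliers of $L$ and $\phi(L)$ agree.
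\end{proof}

\subsection{The orbit and the multiplier}\label{SS_part1}
\begin{proof}[Proof of Theorem \ref{Thm:main}(1)]
Put $u=\delta w_\lambda\in\sigma^{-1}w_\lambda$. For $v<_Ru$, Proposition
\ref{Prop:class} and (H1) give $C_v=\cl(M_v)w_\lambda\in\KK_{\partial\Orb}$. So
(H2) and (C1) imply
$$\cl(\U/\I)\equiv C_uw_\lambda\equiv\pm C_{u'}\pmod{\KK_{\partial\Orb}}$$
for some $u'\in\sigma^{-1}w_\lambda$. Put $z=x^{-1}u'x\in\Sigma$. Then
$C_z=x^{-1}C_{u'}x$ lies in $\KK_{\overline\Orb}$.

Let $\alpha$ be as in Proposition \ref{Prop:square} and put $\beta=x^{-1}\alpha$.
By Lemma \ref{Lem:dual},
$$\beta\otimes_R\beta^*=x^{-1}(\alpha\otimes_R\alpha^*)x=\pm\res C_z .$$
This class is nonzero, because $\epsilon(\alpha\otimes_R\alpha^*)\epsilon$ has
dimension $\dim R$. By Theorem \ref{Thm:B}(b) we get $z\in\dcell$, so
$\Sigma\subset\dcell$ and $\beta\otimes_R\beta^*=\pm[\mathsf L_z]$.

Lemma \ref{Lem:squares} now gives $\mathsf L_z\cong\bA_{Y'}$ with $Y'\cong Y_\I$.
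Theorem \ref{Thm:B}(c) shows that $Y'=\Y_\Sigma$. Finally, $Y_\I\cong Y_\J$ by
Proposition \ref{Prop:wall}.
\end{proof}

\subsection{The dimension}
We keep $u,z,\alpha,\beta$ from Subsection \ref{SS_part1} and write
$d=d(\Y_\Sigma)=d(Y_\I)=d(Y_\J)$.

\begin{Prop}\label{Prop:key}
Let $V\in Y_\I$, and let $E$ be a projective representation of $Q_V$ with
multiplier $\psi_V^{-1}$. There are integers $n_i$, elements
$v_i\leqslant_Ru$ of $W_\lambda$ and projective objects $P_i\in\HC$ such that the
bimodules $N^i=M_{v_i}\otimes_\U P_i$ satisfy
$$\I N^i=0,\qquad \sum_in_i\,[N^i_\dagger:V]=\dim E .$$
\end{Prop}
\begin{proof}
{\it Step 1.} The group $Q_V$ acts linearly on $V\otimes E$. So
$\widetilde E=\operatorname{Ind}_{Q_V}^Q(V\otimes E)$ is a $Q$-equivariant left
$R$-module of dimension $|Y_\I|\dim V\dim E$. Put
$$\gamma=[\widetilde E\otimes_\C\epsilon\bA]\in K^Q(R,\bA).$$
By Lemma \ref{Lem:squares}, $\pm\beta\otimes_R\gamma$ is the class of a bimodule
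that is, as a left module, a sum of modules from $\Y_\Sigma$. By Theorem
\ref{Thm:B}(b),(c), we have $\beta\otimes_R\gamma=\res\xi'$ for some
$\xi'\in\sum_{z'\in\Sigma}\ZZ C_{z'}$.

{\it Step 2.} Apply (C2) to $W'=x^{-1}W_\lambda x$ and
$\Omega=\{x^{-1}vx: v\leqslant_Ru\}$. The set $\Omega D$ contains $z$, so it
contains $\Sigma$. Therefore $\xi'$ lies in the right ideal of $\ZZ W^a$
generated by the elements $x^{-1}C_vx$ with $v\leqslant_Ru$. Put $\xi=x\xi'$.
Then $\res\xi=\alpha\otimes_R\gamma$, and
$$\xi=\sum_{v\leqslant_Ru}C_vw_\lambda\,\theta_v\qquad\text{for some }\theta_v\in\ZZ W^a .$$
Write each $\theta_v[0]\in K_0(\HC)$ as an integer combination of classes of
projective objects. Lemma \ref{Lem:action} then gives
\begin{equation}\label{eq:xi}
\xi[0]=\sum_in_i[N^i]
\end{equation}
with $N^i$ of the required form. We have $\I N^i=0$ by (H1).

{\it Step 3.} Regard \eqref{eq:xi} as an equality of classes of equivariant
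$\A$-modules. Since $[0]=[\A\epsilon]$, the left side is $\xi\epsilon$. By
Proposition \ref{Prop:Morita}(3), the right side is
$\sum n_i[\gr(P^\vee\otimes_\U N^i)]$. Multiply by $\epsilon$ on the left and use
$\epsilon P^\vee=\U_\lambda$. We get
$$\epsilon\xi\epsilon=\sum_in_i[\gr N^i]\quad\text{in }K^G(\Nil).$$
Both sides are combinations of modules supported on $\overline\Orb$. By Lemma
\ref{Lem:inj}, the equality holds in the Grothendieck group of such modules. So
we may restrict it to $S$ and take dimensions. By (W2) and (W3), the right side
gives $\sum n_i\mult N^i$. The left side gives
$$\dim(\epsilon\alpha\otimes_R\gamma\epsilon)=\dim(R\otimes_R\widetilde E)=|Y_\I|\dim V\dim E .$$
It remains to apply \eqref{eq:mult} to the ideal $\I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:main}(2)]
Let $V\in Y_\J$. By Propositions \ref{Prop:key} and \ref{Prop:wall}, $d$ is an
integer combination of numbers $[N_\dagger:V]$, where $N$ runs over
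Harish-Chandra bimodules with $\J N=0$. By \eqref{eq:div}, $d$ is a positive
integer multiple of $\dim V/\Grk(\J)$. Hence $\Grk(\J)\geqslant\dim V/d$. The
opposite inequality is \eqref{eq:LP}.
\end{proof}

\subsection{The formula for Goldie ranks}
We first read off multiplicities from characters.

\begin{Lem}\label{Lem:char}
There is a constant $\kappa\neq0$ with the following property. Let
$\theta\in K_0(\HC)$ be a combination of bimodules supported on $\overline\Orb$,
and write $\BG(\theta)=\sum_\eta c_\eta[\Delta(\eta)]$. Then
$\sum_\eta c_\eta(\lambda,\eta)^b=\kappa\mult\theta$.
\end{Lem}
\begin{proof}
View bimodules as Harish-Chandra modules for the real group underlying $G$. The
class $[\Delta(\eta)]$ corresponds to the principal series with parameter
$(\lambda,\eta)$ \cite[\S6]{BG}. So the character of $\theta$ at $\exp\zeta$,
$\zeta\in\h$, has Weyl numerator
$$\sum_\eta c_\eta\sum_{y\in W}\exp\bigl(\langle y\lambda,\zeta\rangle+\langle y\eta,\bar\zeta\rangle\bigr).$$
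By Schmid and Vilonen \cite{SV}, the leading term at $0$ of the character of a
simple bimodule is its multiplicity times the Fourier transform of the Liouville
measure on the dense orbit of its associated variety. Orbits in $\partial\Orb$
contribute to the numerator only in degrees above $2b$. So the component of
degree $2b$ equals $\mult\theta\cdot p_\Orb$, where $p_\Orb$ is the numerator of
the Fourier transform for $\Orb$.

By Hotta and Kashiwara \cite{HK}, $p_\Orb$ is a nonzero multiple of
$\sum_iq_i(\zeta)q_i(\bar\zeta)$. Here the $q_i$ form a real orthonormal basis of
the Springer representation of $\Orb$, realized in polynomials of degree $b$.
Apply the operator $(\partial_\zeta,\partial_{\bar\zeta})^b$ and evaluate at $0$.
The numerator gives $|W|\sum c_\eta(\lambda,\eta)^b$. The polynomial
$\sum_iq_i(\zeta)q_i(\bar\zeta)$ gives a positive number.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:formula}]
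For $v\in\sigma^{-1}$ and $\eta\in\lambda+\Lambda$ put
$\theta_{v,\eta}=C_{vw_\lambda}w_\lambda[\lambda-\eta]\in K_0(\HC)$. By Lemma
\ref{Lem:action} and (H1), this is an integer combination of bimodules
annihilated by $\I$. Its image under $\BG$ is $\sum_ya_{v,y}[\Delta(y\eta)]$. So
Lemma \ref{Lem:char} gives $f_v(\eta)=\kappa\mult\theta_{v,\eta}$.

Let $V\in Y_\I$ and put $m=|Y_\I|\dim V$. By \eqref{eq:mult}, \eqref{eq:div} and
Theorem \ref{Thm:main}(2) for $\I$, all the numbers $\mult\theta_{v,\eta}$ lie in
$md\,\ZZ$. They generate this group by Proposition \ref{Prop:key}. Indeed, each
$N^i$ there is either supported on $\partial\Orb$, or has a class that is an
integer combination of the $\theta_{v,\eta}$. Thus $g_\sigma=\pm\kappa md$.

Now put $N=(\U/\I)\otimes_\U N_{\lambda-\mu}$. The object $N_{\lambda-\mu}$ is
projective, so (H2), Lemma \ref{Lem:action} and \eqref{eq:Nnu} give
$\mult N=\mult\theta_{\delta,\mu}$. The space
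$N_\dagger=R\otimes_\Walg(N_{\lambda-\mu})_\dagger$ is dual to $\mathsf TR$, so
it has dimension $m\dim\mathsf TV$. Since $\mathsf TV\in Y_\J$, Theorem
\ref{Thm:main}(2) gives
$$|f_\delta(\mu)/g_\sigma|=\dim\mathsf TV/d=\Grk(\J).$$

Finally, $f_v$ has degree at most $b$. By Newton's interpolation formula, its
values on $\lambda+\Lambda$ are integer combinations of its values at the listed
points.
\end{proof}

\end{document}
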